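\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPone}{\mathbb{CP}^1}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\hD}{\mathbb{D}}
\newcommand{\del}{\partial}
\newcommand{\inv}{^{-1}}
\renewcommand{\epsilon}{\varepsilon}

\title[Nori's theorem for symplectic curves]{Nori's theorem for symplectic curves and its sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the complement of a symplectic curve in the projective plane, with arbitrary singularities, has Abelian fundamental group if each component has positive normal bundle and positive first Chern number in an embedded resolution. For complex curves the first condition suffices, by a theorem of Nori. We show that the second, which is linear in the degree, is asymptotically optimal: just beyond it, every group generated by finitely many conjugate torsion elements occurs as a quotient. This also gives symplectic curves with non-trivial Alexander polynomial whose complex counterparts all have cyclic fundamental group.
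\end{abstract}

\maketitle

\section{Introduction}

A basic principle in the topology of complex plane curves is that a curve with few singularities has a complement with Abelian fundamental group. Zariski stated this for nodal curves, and Fulton~\cite{Ful} and Deligne~\cite{Del} proved it. Nori~\cite{Nor} extended it to arbitrary singularities, under a numerical condition which allows quadratically many singular points in terms of the degree.

A \emph{symplectic curve} is a reduced curve in $\CP$ that is $J$-holomorphic for some almost-complex structure $J$ compatible with the Fubini--Study form~\cite{GS}. Awada and Golla~\cite{AG} showed that Libgober's divisibility relations for the Alexander polynomial hold for these curves, and asked how far their invariants can differ from those of complex curves with the same singularities. Here we determine what becomes of Nori's theorem.

\subsection{Main results}
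Let $\sC=\sC_1\cup\dots\cup\sC_\ell$ be a symplectic curve whose components have degrees $d_i$ and geometric genera $g_i$. Let $X\to\CP$ be the minimal sequence of blow-ups after which the total transform $D$ of $\sC$ has only nodes. Call $\sigma_i$ the sum of the multiplicities of the strict transforms of $\sC_i$ at the centres of these blow-ups. For an irreducible curve, a node contributes $0$ to $\sigma$, a simple cusp contributes $4$, and an ordinary point of multiplicity $m\ge3$ contributes $m$.

The strict transform $\tilde\sC_i\subset X$ is immersed. Its first Chern number is $3d_i-\sigma_i$, and its normal bundle has degree $3d_i-\sigma_i+2g_i-2$. Nori's theorem~\cite[Proposition~3.27 and Section~6]{Nor} says that, if $\sC$ is complex and
\begin{equation}\label{e:nori}
\sigma_i<3d_i+2g_i-2\qquad\text{for every } i,
\end{equation}
then $\pi_1(\CP\setminus\sC)$ is Abelian. For an irreducible curve whose singularities are ordinary points of multiplicities $m_p\geq 3$, inequality~\eqref{e:nori} reads $\sum m_p^2<d^2$.

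\begin{thm}\label{t:main}
Let $\sC$ be a symplectic curve satisfying~\eqref{e:nori}. The meridians of every component with $\sigma_i<3d_i$ are central in $\pi_1(\CP\setminus\sC)$. In particular, if $\sigma_i<3d_i$ for every $i$, then $\pi_1(\CP\setminus\sC)$ is Abelian.
\end{thm}

For components of positive genus, $\sigma_i<3d_i$ already implies~\eqref{e:nori}.

\begin{cor}\label{c:cyclic}
If $\sigma_i<3d_i-2$ for every $i$, then $\pi_1(\CP\setminus\sC)$ is Abelian, and the Alexander polynomial of $\sC$ with respect to a generic line is $(1-t)^{\ell-1}$. For instance, an irreducible symplectic curve of degree $d$ with any number of nodes and fewer than $(3d-2)/4$ cusps has group $\Z/d\Z$.
\end{cor}

The additional hypothesis in Theorem~\ref{t:main} cannot be dropped.

\begin{thm}\label{t:sharp}
Let $G$ be a group generated by $r\ge2$ conjugate elements $\gamma_1,\dots,\gamma_r$ of order $n\ge2$, and let $a=rn$. Let $m\ge0$ be a multiple of $3n$, and let $j>a$ be congruent to $1$ modulo $3$. There is an irreducible symplectic curve $\sC$ of degree $d$, where
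\[
3d=a(j+8)+m(j+7),
\]
such that:
\begin{itemize}
\item[(i)] its singularities are $j$ ordinary points of multiplicity $a$ and $j+7$ ordinary points of multiplicity $a+m$;
\item[(ii)] there is an epimorphism $\pi_1(\CP\setminus\sC)\to G$ sending a meridian to $\gamma_1$.
\end{itemize}
\end{thm}

These curves have
\[
\sigma=3d+a(j-1)<3d\Bigl(1+\frac{a}{a+m}\Bigr).
\]
For fixed $m$ and $j\to\infty$, the sum $\sum m_p^2$ grows only linearly in $d$, so~\eqref{e:nori} holds. Taking $m$ large, we see that \emph{the constant $3$ in Theorem~\ref{t:main} cannot be replaced by $3+\epsilon$ for any $\epsilon>0$}, even for irreducible curves of large degree with singularities of bounded multiplicity.

\begin{cor}\label{c:examples}
\leavevmode
\begin{itemize}
\item[(i)] Let $Q\neq1$ be a product of cyclotomic polynomials with $Q(1)=1$. There is an irreducible symplectic curve whose Alexander polynomial with respect to a generic line is divisible by $Q$, such that irreducible complex curves with the same degree and singularities exist and all have Alexander polynomial $1$.
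\item[(ii)] For every $d\ge20$ divisible by $4$, there are infinitely many irreducible symplectic curves of degree $d$, with pairwise non-homeomorphic complements, whose singularities are $3d/2-9$ ordinary quadruple points. Every irreducible complex curve with these data has cyclic group.
\end{itemize}
\end{cor}

Part (i) answers a question raised in~\cite[Section~1.2]{AG}.

\subsection{History and perspectives}
Li, Li, and Sun~\cite{LLS} recently proved that nodal symplectic curves are isotopic to complex curves, which implies the nodal case of Theorem~\ref{t:main}. Our proof does not use any isotopy result.

Following Nori, we study the cover associated to a punctured neighbourhood of one component; see also Napier and Ramachandran~\cite{NR}. Their arguments show that this cover is finite by using meromorphic functions or holomorphic sections, which are not available here. We show instead that it is compact, by a maximum principle for pseudoholomorphic cycles (Proposition~\ref{p:max}). One step, that a cusp gives a saddle rather than a maximum, is an idea of Shevchishin~\cite[Section~4.5]{She}, which we reprove in the form we need.

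Non-algebraic curves were obtained by braiding the members of a pencil by Moishezon~\cite{Moi}, by Auroux, Donaldson, and Katzarkov~\cite{ADK}, and recently by Suciu~\cite{Suc}. Greuel and Kulikov~\cite{GK} studied the realisation of Alexander polynomials by such curves. The point of Theorem~\ref{t:sharp} is the small number of singularities. We achieve it by confining the non-Abelian monodromy to a cable of bounded size around a nodal cubic.

We do not know whether the curves covered by Corollary~\ref{c:cyclic} are always isotopic to complex curves.

\subsection*{Organisation of the paper}
Section~\ref{S2} collects the facts we use about pseudoholomorphic curves. We prove the maximum principle in Section~\ref{S3}, and Theorem~\ref{t:main} in Section~\ref{S4}. Section~\ref{S5} contains the proof of Theorem~\ref{t:sharp}.

\subsection*{Notation and conventions}
Dimensions are real. A \emph{cycle} is a finite sum of closed irreducible $J$-holomorphic curves with positive integer coefficients; it is \emph{connected} if its support is. We write $c_1(A)$ for the value of the first Chern class of the ambient manifold on $A$. Alexander polynomials are defined as in~\cite{AG}, up to units of $\mathbb{Q}[t,t\inv]$.

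\section{Preliminaries on symplectic and pseudoholomorphic curves}\label{S2}

\subsection{Resolutions}\label{ss:res}
After a perturbation of $\sC$ and $J$ near the singular points, which does not change the homeomorphism type of $(\CP,\sC)$, we may assume that $J$ is integrable near them~\cite{McD,MW}; see also~\cite[Section~3]{GS}. Thus the resolution $X$ is defined, and it carries a symplectic form $\omega$ taming $J$.

We may also assume the following. For each component $D_i$ of $D$ there are a holomorphic line bundle $N_i$ on the normalisation of $D_i$, an open disc bundle $U_i\subset N_i$, and a $J$-holomorphic immersion $\psi_i\colon U_i\to X$ extending the normalisation map, such that $\psi_i\inv(D)$ consists of the zero section and finitely many fibres.

To arrange this, choose small charts at the nodes in which the branches are the axes and $J$ is standard at the origin. Extend the resulting product structures to tubular neighbourhoods whose differentials are $C^0$-close to being $J$-linear along $D$. Give each $N_i$ a holomorphic structure extending the product one near the nodes. This defines a complex structure near $D$ which is $C^0$-close to $J$, hence tame, and we interpolate with $J$ away from $D$.

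\subsection{Moduli spaces}
Let $(Y,J)$ be an almost-complex $4$-manifold, and let $u\colon\Sigma\to Y$ be a closed, connected, simple $J$-holomorphic curve of genus $g$. Put $I=2(c_1(u)+g-1)$, and let $\kappa$ be the total order of the zeros of $du$. We use positivity of intersections and Gromov compactness freely~\cite{MS}. The latter applies to cycles of bounded area in a compact set, since the adjunction formula bounds the genera of their components. We also need the following facts.

\begin{itemize}
\item[(F1)] \cite{IS} The image of $du$ extends to a complex line subbundle $T_u\subset u^*TY$. The linearised equation induces a real Cauchy--Riemann operator $D_u$ on $N_u=u^*TY/T_u$, and $u$ is regular if and only if $D_u$ is onto. In that case the moduli space is a manifold of dimension $I$ near $u$. Its tangent space surjects onto $\ker D_u$, which has dimension $I-2\kappa$. Moreover, let $\nu$ be a vector field on $\Sigma$, smooth away from the zeros of $du$ and meromorphic near them, with poles of order at most that of the zeros. Then $du(\nu)$ is an infinitesimal deformation of $u$.

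\item[(F2)] \cite{HLS} If $u$ is an immersion and $c_1(u)\ge2$, then $u$ is regular, and evaluation $\ker D_u\to (N_u)_z$ is onto for every $z\in\Sigma$.

\item[(F3)] \cite[Section~6]{CM}, \cite[Appendix~A]{Wen} Consider the universal moduli space of simple curves, possibly disconnected, with distinct marked points, where $J$ varies on an open set containing the curves. The evaluation of holomorphic jets of any order at the marked points is a submersion. Here the $k$-jet at a point is recorded by the vectors $u,\del_su,\dots,\del_s^ku$, where $s$ is the real part of a local coordinate.

\item[(F4)] \cite[Theorem~1]{Sik} Let $u,u'$ be regular simple curves with distinct images, meeting transversely at $u(x)=u'(x')$. Join their domains at $x$ and $x'$. A neighbourhood of the resulting stable curve is parametrised homeomorphically by the deformations of $u$, those of $u'$, and a small parameter $\tau\in\C$. For $\tau\neq0$ the node of the domain is replaced by a neck $\zeta\zeta'=\tau$.
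\end{itemize}

A zero of $du$ is an \emph{ordinary cusp} if, in local coordinates in which $J$ is standard at the origin,
\[
u(\zeta)=b_2\zeta^2+b_3\zeta^3+O(|\zeta|^4)
\]
with $b_2,b_3$ independent over $\C$. Such an expansion, with arbitrary $b_2,b_3$, exists at every zero of $du$, because $|\bar\del u|=O(|u||du|)$.

\section{A maximum principle for pseudoholomorphic cycles}\label{S3}

\begin{prop}\label{p:max}
Let $(Y,J_0)$ be a connected almost-complex $4$-manifold such that $J_0$ is tamed by a symplectic form on every relatively compact open set. Let $S$ be a closed, irreducible, immersed $J_0$-holomorphic curve whose class $\beta$ is primitive, with $\beta^2>0$ and $c_1(\beta)\ge2$. If all connected cycles in the class $\beta$ lie in a fixed compact set, then $Y$ is compact.
\end{prop}

Suppose that $Y$ is not compact. Choose a compact set $K$ containing all these cycles in its interior, and an open set $W\supset K$ which is the interior of a compact submanifold. Since $Y$ is connected and non-compact, there is a function $f$ without critical points on $W$.

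For $J$ close to $J_0$ on $W$, let $\sZ_J$ be the space of connected $J$-holomorphic cycles contained in $K$ and homologous to $S$ in $W$. It is compact. By Gromov compactness, all its members lie in the interior of $K$ if $J$ is close enough to $J_0$. By (F2), it contains an irreducible curve close to $S$. In particular it is non-empty, and
\begin{equation}\label{e:nef}
\beta\cdot A\ge0\quad\text{for every $J$-holomorphic curve } A\subset W.
\end{equation}
We will show that, for generic $J$, the function $f$ cannot attain a maximum on the union of the members of $\sZ_J$. This contradicts compactness.

\subsection{Critical points}
On the moduli space of regular simple curves with one marked point, let $F(u,z)=f(u(z))$. Suppose that $(u,z)$ is a critical point of $F$. Then $df$ vanishes on $(T_u)_z$; if $du(z)=0$, this follows from the last assertion in (F1). So $df$ induces a non-zero real functional $\lambda$ on $(N_u)_z$, and $\lambda(\eta(z))=0$ for all $\eta\in\ker D_u$. Since $D_u$ is onto, there is a unique distribution $\xi$ with
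\[
\langle\xi,D_u\eta\rangle=\lambda(\eta(z))\quad\text{for all smooth }\eta.
\]
Away from $z$, it is a smooth solution of the adjoint equation, and by unique continuation it does not vanish on any open set.

Suppose that $D_u\eta=0$ away from a point $x\ne z$, and that $\eta=\varrho/\zeta+O(1)$ in a coordinate centred at $x$. Then $D_u\eta$ is a multiple of the Dirac mass at $x$. In suitable trivialisations we obtain
\begin{equation}\label{e:residue}
\lambda(\eta(z))=\operatorname{Re}\bigl(\xi(x)\varrho\bigr).
\end{equation}

\begin{lem}\label{l:generic}
For generic $J$, all simple curves in $W$ are regular, and every critical point $(u,z)$ of $F$ has the following properties:
\begin{itemize}
\item[(a)] $du(z)\ne0$, and all zeros of $du$ are ordinary cusps;
\item[(b)] $\xi$ does not vanish at any cusp;
\item[(c)] if $u$ is an immersion, then every simple curve with a different image can be approximated by curves that meet $u$ only transversely, at points $x\neq z$ with $\xi(x)\ne0$.
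\end{itemize}
\end{lem}

\begin{proof}
Stratify the universal moduli space by the orders $k_1,k_2,\dots$ of the zeros of $du$. By (F3), a zero of order $k$ costs $4k-2$ dimensions.

Now add the marked point $z$ and impose that $df$ vanish on $(T_u)_z$. If $du(z)\ne0$, the resulting stratum has dimension, relative to the space of almost-complex structures,
\[
I-\sum(4k_i-2)\le I-2\kappa,
\]
with equality only if all $k_i=1$. If $du(z)=0$, or if a simple zero of $du$ is not an ordinary cusp, the dimension drops by at least $2$ more.

We claim that criticality imposes at least $I-2\kappa$ further independent conditions. We also claim that the equation $\xi(x)=0$, at a marked point $x\neq z$, imposes two more.

In the first case let $V=\ker D_u$. In the second let $V$ be the space of solutions with at most a simple pole at $x$, which has dimension $I-2\kappa+2$. Lift a basis of $V$ to solutions $v_\alpha$ of the full linearised equation, with a Dirac source at $x$ if necessary. Since the full linearised operator is onto, the $v_\alpha$ extend smoothly to nearby points of the universal space. The functions $df(v_\alpha(z))$ vanish on the locus in question, by~\eqref{e:residue}.

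Vary $J$ near an injective immersed point of $u$, away from the marked points, by a variation that vanishes along the curve. The map $u$ remains holomorphic and stays in its stratum. The operator $D_u$ changes by a real-linear term $\Phi$ of order zero, supported in a small disc, and $\Phi$ can be prescribed through the normal derivative of the variation. If $\eta_\alpha\in V$ is the normal part of $v_\alpha$, the derivative of $df(v_\alpha(z))$ is
\[
-\langle\xi,\Phi\eta_\alpha\rangle.
\]
Neither $\xi$ nor any non-zero element of $V$ vanishes on the disc. So these functionals of $\Phi$ are independent, proving both claims. Statements (a) and (b) now follow from the Sard--Smale theorem.

For (c), add a second curve $u'$ of index $I'$, and marked points with $u(x)=u'(x')$. This raises the dimension by $I'$. The variations above can be chosen away from $u'$, so the two claims still hold. By (F3), failure of transversality at $(x,x')$ costs at least two dimensions, and so does the condition $x=z$. The condition $\xi(x)=0$ costs two by the second claim. Hence, for generic $J$, the curves $u'$ that violate (c) lie in the images of countably many manifolds of dimension at most $I'-2$. Their complement is dense.
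\end{proof}

\subsection{Cusps and intersections}
Fix a generic $J$ and a critical point $(u,z)$.

\begin{lem}\label{l:cusp}
If $(u,z)$ is a local maximum of $F$, then $u$ is an immersion.
\end{lem}

\begin{proof}
Otherwise $u$ has an ordinary cusp $x\neq z$, with $\xi(x)\ne0$. Choose a vector field $\nu$ equal to $c/\zeta$ near $x$ and smooth elsewhere, where $c\in\C$. By (F1), $v=du(\nu)$ is tangent to a path of curves $u_s$. Near $x$ we write $u_s=u+sv+s^2v_2+O(s^3)$, where
\[
v=c(2b_2+3b_3\zeta)+O(|\zeta|^2).
\]
On compact subsets of $\Sigma\setminus\{x\}$, precompose $u_s$ with the flow of $\nu$ at time $-s$. The first-order term cancels. The normal part $\eta$ of the second-order term therefore satisfies $D_u\eta=0$ on $\Sigma\setminus\{x\}$. Near $x$, that term is
\[
v_2-\tfrac12\,dv(\nu)=-\tfrac32\,c^2b_3/\zeta+O(1).
\]
The vector $b_3$ is non-zero in $(N_u)_x$. By~\eqref{e:residue}, we can choose $c$ so that $\lambda(\eta(z))>0$. The value of $f$ at the image of $z$ then increases by $s^2\lambda(\eta(z))+O(s^3)$, a contradiction.
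\end{proof}

\begin{lem}\label{l:glue}
Suppose that $u$ is an immersion, and that a simple curve $u'$ with a different image meets it transversely at a point $x\ne z$ with $\xi(x)\ne0$. Then there are smoothings of this intersection, arbitrarily close to $u\cup u'$, on which $f$ takes values larger than $f(u(z))$.
\end{lem}

\begin{proof}
Away from $x$, the part of a glued curve near $u$ is the graph of a section of $N_u$. Choose $I$ real linear functionals, each evaluating a section at a point other than $x$, that form a basis of $(\ker D_u)^*$. Their values are local coordinates on the moduli space near $u$. By (F4) and a degree argument, for each small $\tau$ there is a glued curve $u_\tau$ whose section $\eta_\tau$ is annihilated by these functionals. Moreover $u_\tau\to u\cup u'$ as $\tau\to0$.

Fix a small $R>0$, and consider the neck $\{\zeta\zeta'=\tau,\ |\zeta|,|\zeta'|\le R\}$. Let $w$ be a complex-valued local defining function for the branch of $u$, such that $dw$ is $J$-linear along that branch and $w(u'(\zeta'))=\zeta'+O(|\zeta'|^2)$. Then
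\[
|\bar\del(w\circ u_\tau)|\le C\,|w\circ u_\tau|\,|du_\tau|.
\]
In the cylindrical metric, $|du_\tau|$ is $O(R)$ and decays exponentially away from the two ends~\cite[Section~4.7]{MS}. Solving a $\bar\del$-equation with the Cauchy kernel of the cylinder gives
\[
w\circ u_\tau=e^\varphi h,\qquad h \text{ holomorphic},\qquad |\varphi|\le CR,
\]
with $C$ independent of $R$ and of small $\tau$.

On $|\zeta'|=R$ we have $h=\zeta'(1+O(R))$. So the Laurent coefficients of $h$ in $\zeta'$ satisfy $h_1=1+O(R)$ and $|h_k|\le CR^{1-k}$ for $k\ge1$. Hence, on compact subsets of $\{0<|\zeta|\le R\}$,
\begin{equation}\label{e:neck}
h=h_-(\zeta)+h_1\tau/\zeta+O(|\tau|^2),
\end{equation}
where $h_-$ is holomorphic on the whole disc $|\zeta|\le R$.

Let $n_\tau$ be the sum of $|\tau|$ and the supremum of $|\eta_\tau|$ outside $\{|\zeta|<R/2\}$. By the maximum principle, $h_-=O(n_\tau)$. Let $\tau\to0$ along a ray. By~\eqref{e:neck} and elliptic estimates, along a subsequence $\tau/n_\tau$ converges to some $\tau_0$, and $\eta_\tau/n_\tau$ converges on compact subsets of $\Sigma\setminus\{x\}$ to a solution $\eta$ of $D_u\eta=0$. This solution has at most a simple pole at $x$, with residue $\tau_0(1+O(R))$.

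If $\tau_0=0$, then $\eta$ is a non-zero element of $\ker D_u$ annihilated by a basis of functionals, which is impossible. So $\tau_0\neq0$. By~\eqref{e:residue}, for small $R$ and a suitable ray we have $\lambda(\eta(z))>0$. The value of $f$ on the graph of $\eta_\tau$ over $z$ is $f(u(z))+n_\tau(\lambda(\eta(z))+o(1))$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:max}]
Let $Z\in\sZ_J$ contain a point where $f$ attains its maximum over all members of $\sZ_J$. Write this point as $u(z)$, where $u$ parametrises a component $A$ of $Z$. Replacing a component by a nearby curve, with the same multiplicity, gives another member of $\sZ_J$. Thus $(u,z)$ is a local maximum of $F$, and $u$ is an immersion by Lemma~\ref{l:cusp}.

If $A$ is the only component of $Z$, then $[A]=\beta$, since $\beta$ is primitive. By (F2), evaluation at $z$ is onto, so $\lambda=0$, a contradiction.

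Otherwise $A$ meets another component $B$. After moving $B$ as in Lemma~\ref{l:generic}(c), we can apply Lemma~\ref{l:glue}. Replace one copy of $A$ and one copy of $B$ in $Z$ by the glued curve $A'$. It remains to check that the new cycle is connected, since this contradicts maximality.

Write $Z=kA+lB+Z'$, where $Z'$ contains neither $A$ nor $B$. Each connected component of $Z'$ meets $A\cup B$, hence meets $A'$. Suppose that a remaining copy of $A$, say, is not connected to $A'$. Then $k\ge2$, the curve $A$ misses $Z'$, and $A^2=-A\cdot B$. By~\eqref{e:nef},
\[
0\le\beta\cdot A=(l-k)\,A\cdot B,
\]
so $l\geq k$. A copy of $B$ therefore remains. It meets $A$, so it is not connected to $A'$ either. By symmetry, $Z'=0$, $k=l$, and $B^2=-A\cdot B$. This gives $\beta^2=0$, a contradiction.
\end{proof}

\section{Abelian fundamental groups}\label{S4}

Assume~\eqref{e:nori}, and suppose that $\sigma_1<3d_1$. We use the notation of Section~\ref{ss:res}, with $D_1=\tilde\sC_1$, and put $U_i^\circ=U_i\setminus\psi_i\inv(D)$. The class $\mu_i$ of a fibre circle is central in $\pi_1(U_i^\circ)$. Let $H$ be the image of $\pi_1(U_1^\circ)$ in $\pi_1(X\setminus D)=\pi_1(\CP\setminus\sC)$. It suffices to prove that $H$ is the whole group.

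\subsection{The covering space}
Let $Y^\circ\to X\setminus D$ be the cover associated to $H$; it may a priori be infinite. A \emph{tube} over $D_i$ is a connected component $T$ of the pull-back of this cover to $U_i^\circ$. Since $\mu_i$ is central, all its orbits on a fibre of $T\to U_i^\circ$ have the same cardinality $e(T)$. We call $T$ \emph{bad} in two cases:
\begin{itemize}
\item $D_i$ is a component of $\tilde\sC$ and $e(T)>1$;
\item $D_i$ is an exceptional curve and $e(T)=\infty$.
\end{itemize}

Let $P$ be a small polydisc in which $D$ consists of one or both axes. A \emph{sheet} over $P$ is a component of the preimage of $P\setminus D$. It lies in one tube for each branch of $D$ in $P$. If these tubes are not bad, the sheet is a finite cover of $P\setminus D$. It then extends uniquely to a normal complex surface, finite over $P$, with at most one cyclic quotient singularity.

Add all these extensions to $Y^\circ$, and resolve the singularities. We obtain a connected almost-complex manifold $Y$ and a pseudoholomorphic map $\pi\colon Y\to X$. We will measure the area of curves in $Y$ with $\pi^*\omega$. For a tube $T$ over $D_i$, write $\overline T$ for its closure in the pull-back of $Y$ to $U_i$. If $T$ is bad, the image of $\overline T$ misses the zero section.

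On a relatively compact open subset of $Y$ there is a taming form, by Thurston's argument (compare~\cite{Gom}). Indeed, take a closed form $\Theta$ representing minus a combination of the curves introduced by the resolution, positive on each of them. Over each polydisc choose a function $\phi_\alpha$ such that $\Theta+dd^c\phi_\alpha>0$. Let $\chi_\alpha$ be a partition of unity on $X$. Then
\[
\Theta'=\Theta+d\sum(\chi_\alpha\circ\pi)\,d^c\phi_\alpha
\]
is positive on $\ker d\pi$, so $\pi^*\omega+\epsilon\Theta'$ is taming for small $\epsilon>0$.

\subsection{Compactness}

\begin{lem}\label{l:positive}
No closed curve in $Y$ meets $\overline T$, if $T$ is a bad tube over a component of $\tilde\sC$.
\end{lem}

\begin{proof}
By~\eqref{e:nori}, the bundle $N_i$ has a Hermitian metric of positive curvature, and we may take $U_i=\{\|w\|<\epsilon\}$. The function $\|w\|^{-2}$ is strictly plurisubharmonic off the zero section. The intersection of a closed curve with $\overline T$ is proper over $U_i$, and its image misses the zero section. If it were non-empty, $\|w\|^{-2}$ would attain a maximum on it, which is impossible.
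\end{proof}

\begin{lem}\label{l:negative}
For every $\Lambda>0$ there is $\delta>0$ such that no closed curve of area at most $\Lambda$ meets a bad tube within distance $\delta$ of the zero section.
\end{lem}

\begin{proof}
Otherwise there are curves $Z_k$ of area at most $\Lambda$ and bad tubes $T_k$ in which $Z_k$ approaches the zero section. By Lemma~\ref{l:positive}, we may assume that the $T_k$ lie over a fixed exceptional curve $E=D_i$. We pass to subsequences freely.

The images of $Z_k\cap\overline T_k$ in $U_i$ are closed analytic curves of bounded area, disjoint from $E$. By Bishop's theorem~\cite{Bis} they converge to an analytic curve. The limit meets $E$. It must then contain $E$, since isolated intersections persist. Thus, over the complement of finitely many arbitrarily small discs in $E$, a component of $Z_k\cap T_k$ is a branched cover of bounded degree, converging to the zero section.

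Let $E^\circ$ be $E$ with the nodes of $D$ removed. It follows that $\pi_1(T_k)$ has image of finite index in $\pi_1(E^\circ)$. It also injects, because $e(T_k)=\infty$. So $T_k$ is homotopy equivalent to a finite cover $\hat E$ of $E^\circ$, whose degree we call $n(T_k)$.

The ends of $\hat E$ correspond to the sheets of $T_k$ over the nodes. Consider an end over the node $E\cap D_j$. The group of its sheet is generated by
\[
p\mu_j+q\mu_i,
\]
where $p>0$ is the degree of the end. In $H_1(U_i^\circ)$, the only relation is $(E\cdot E)\mu_i+\sum_j\mu_j=0$, and the ends of $\hat E$ sum to zero. Therefore
\begin{equation}\label{e:euler}
n(T_k)\,|E\cdot E|\le\sum_{\text{ends}}|q|.
\end{equation}

If $q\neq0$, the tube over $D_j$ containing this sheet has $e=\infty$; we call it \emph{adjacent} to $T_k$. The branched cover found above surjects onto $\hat E$ away from the small discs. So $Z_k$ approaches the zero section in the adjacent tube as well. By Lemma~\ref{l:positive}, $D_j$ is exceptional, and we can repeat the argument there. Seen from that tube, the same end has degree $|q|$ and coefficient $\pm p$.

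Each new tube contributes a definite amount of area to $Z_k$, in a region disjoint from those already counted. After boundedly many steps we therefore obtain, for large $k$, a finite collection of such tubes that is closed under adjacency.

The exceptional curves span a negative definite lattice. So there are positive weights $r_i$ with
\[
r_i|D_i\cdot D_i|>\sum_{j\ne i}r_j\,D_i\cdot D_j,
\]
where $i$ and $j$ index exceptional curves. Write $i(T)$ for the index of the curve below $T$. Multiply~\eqref{e:euler} by the weight, sum over the collection, and count each end with $q\ne0$ from its other side. This gives
\[
\sum_T n(T)\,r_{i(T)}\,|D_{i(T)}\cdot D_{i(T)}|\ \le\ \sum_T n(T)\sum_{j\neq i(T)}r_j\,D_{i(T)}\cdot D_j,
\]
contradicting the choice of the weights.
\end{proof}

\begin{lem}\label{l:compact}
Connected cycles in $Y$ of positive area at most $\Lambda$, passing through a given point, lie in a fixed compact set.
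\end{lem}

\begin{proof}
Let $Y_\delta\subset Y$ be the closure of the complement, in $Y^\circ$, of the regions excluded by Lemma~\ref{l:negative}. After decreasing $\delta$, all our cycles lie in $Y_\delta$. For $y\in Y_\delta$, let $V(y,\rho)$ be the component containing $y$ of the preimage of the ball of radius $\rho$ about $\pi(y)$.

Fix $\rho\ll\delta$. The ball of radius $8\rho$ meets only branches of $D$ along which the sheet of $y$ is not bad. So $V(y,8\rho)$ is proper over that ball. It follows that, for any compact set $K'$, the union of the sets $V(y,6\rho)$ with $y\in K'\cap Y_\delta$ is relatively compact.

By monotonicity in $X$, a connected cycle of positive area through $y$ has area at least $c\rho^2$ in $V(y,\rho)$, for a uniform $c>0$. Choose a maximal family of points $y_\alpha$ on the cycle for which the sets $V(y_\alpha,\rho)$ are disjoint. There are at most $\Lambda/(c\rho^2)$ of them, and the sets $V(y_\alpha,3\rho)$ cover the cycle. Since the cycle is connected, applying the previous paragraph a bounded number of times proves the lemma.
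\end{proof}

\subsection{The proof of Theorem~\ref{t:main}}
By the definition of $H$, the map $U_1^\circ\to X\setminus D$ lifts to $Y^\circ$. The sheets met by this lift have degree one. So it extends to a holomorphic immersion $U_1\to Y$, along which $\pi$ is a local isomorphism.

Since $\sigma_1<3d_1$ and~\eqref{e:nori} holds, $\deg N_1\ge\max(1,2g_1-1)$. Hence $N_1^{\otimes3}$ has a holomorphic section $s$ with simple zeros. For small $\epsilon$, the curve $\{w^3=\epsilon s\}\subset U_1$ is smooth and connected. Its image in $Y$ is immersed, with first Chern number at least $3$ and square at least $9$.

Blow up a generic point of this curve, and call $Y'$ the resulting manifold and $S$ the strict transform. Then $c_1(S)\ge2$ and $S\cdot S>0$. The class of $S$ is primitive, since it meets the new exceptional sphere once. Connected cycles in this class meet that sphere and all have the same area, so they lie in a compact set by Lemma~\ref{l:compact}. Proposition~\ref{p:max} shows that $Y'$, and hence $Y$, is compact.

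Consequently there are no bad tubes: in a bad tube, a sequence approaching the zero section has no limit point in $Y$. Thus every meridian of $\sC$ acts trivially on the fibre of $Y^\circ\to X\setminus D$. The meridians generate $\pi_1(\CP\setminus\sC)$, so $H$ is the whole group, and $\mu_1$ is central. \qed

\begin{proof}[Proof of Corollary~\ref{c:cyclic}]
The first assertion is a special case of Theorem~\ref{t:main}. Adding a generic line $L$ preserves the hypothesis, so $\pi_1(\CP\setminus(\sC\cup L))\cong\Z^\ell$. The Alexander module is then $\mathbb{Q}^{\ell-1}$, with trivial action of $t$.
\end{proof}

\section{Curves beyond the threshold}\label{S5}

We now prove Theorem~\ref{t:sharp}. Write $\gamma=\gamma_1$, and let
\[
\mathbf u=(\gamma_1,\dots,\gamma_1,\ \dots,\ \gamma_r,\dots,\gamma_r)\in G^a,
\]
where each generator is repeated $n$ times. The entries of $\mathbf u$ generate $G$ and have product $1$.

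\subsection{Group-theoretic preliminaries}
The braid group acts on tuples by Hurwitz moves. Equivalently, the diffeomorphisms of a punctured disc that fix its boundary act on flat $G$-bundles trivialised along the boundary. The next lemma is a familiar device from the theory of Hurwitz spaces; compare~\cite[Appendix]{FV}.

\begin{lem}\label{l:hurwitz}
For $j\ge2$ and $h\in\Z$, the concatenation of $j$ copies of $\mathbf u$ is Hurwitz equivalent to $(\gamma^h\mathbf u\gamma^{-h},\gamma,\dots,\gamma)$.
\end{lem}

\begin{proof}
Let $\mathbf b$ be a block of consecutive entries with product $1$, and let $g$ be an adjacent entry. Then $(\mathbf b,g)\sim(g,\mathbf b)$ and $(\mathbf b,g)\sim(g,g\inv\mathbf bg)$. So $\mathbf b$ can be conjugated by any element of the group generated by the other entries, while these stay fixed.

Using the first copy of $\mathbf u$, conjugate each block $(\gamma_i,\dots,\gamma_i)$ in the other copies to $(\gamma,\dots,\gamma)$. Then conjugate the first copy by $\gamma^h$.
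\end{proof}

\subsection{The curve}
Let $Z$ be a nodal cubic, with normalisation $\Sigma$ and normal bundle $N$, of degree $7$. Choose smooth points $x_1,\dots,x_{j+7}$ of $Z$, and define $d'$ by
\[
3d'=a(j-1)+m(j+7).
\]
Our assumptions imply that $d'$ is a multiple of $n$ and that $d'>3m$.

There is an irreducible complex curve $M$ of degree $d'$ with the following properties. It has ordinary $m$-fold points at the $x_k$, with branches transverse to $Z$, and it is otherwise smooth. It meets $Z$ transversely in $a(j-1)$ further smooth points of $Z$.

For $m=0$, take a generic curve. For $m>0$, blow up the $x_k$, and let $L$ be the class of degree $d'$ with multiplicity $m$ at each of them. The class $L-m\tilde Z$ is pulled back from $\mathcal O(d'-3m)$. For $0\le i\le m$, the degree of $L-i\tilde Z$ on the genus-one curve $\tilde Z$ is $a(j-1)+i(j-2)\ge2$. By descending induction, $H^1(L-i\tilde Z)=0$. So $|L|$ restricts onto a base-point-free system on $\tilde Z$, and it has no base points elsewhere. Since $L$ is big, Bertini's theorem provides $M$.

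Write $\hD$ for the disc of a small radius $R$. Choose an immersed tubular neighbourhood $\psi$ of $\Sigma$, defined on the $\hD$-bundle of $N$, with these properties:
\begin{itemize}
\item In suitable local coordinates $(x,y)$, where $y$ is the fibre coordinate, $\psi$ is holomorphic near the fibres over the points of $M\cap Z$, the points $x_k$, the preimages $x_0,x_\infty$ of the node, and $j$ further points $z_1,\dots,z_j$.
\item The only overlap identifies the bidiscs $\hD\times\hD$ at $x_0$ and $x_\infty$, by $(x,y)\mapsto(y,x)$.
\item $\psi\inv(M)$ consists of $a(j-1)$ fibres and, for each $k$, of $m$ discs inside $\hD_k\times\hD$. Here $\hD_k$ is a small disc around $x_k$, and the $m$ discs miss $\del\hD_k\times\hD$.
\end{itemize}
Let $\hD_0$ be the disc of radius $R$ at $x_0$. Let $\Delta$ be $\Sigma$ with the open disc of radius $R$ at $x_\infty$ removed, and let $B$ be the $\hD$-bundle over $\Delta$. The image of $\psi$ is obtained from $B$ by identifying $\del\Delta\times\hD$ with $\hD_0\times\del\hD$.

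Choose distinct non-zero numbers $c_1,\dots,c_a$, much smaller than $R$. Let $V\subset\Delta$ consist of the points $c_i\in\hD_0$ and the $a(j-1)$ simple intersections with $M$. Thus $|V|=aj$.

Let $\chi\colon[0,R]\to[0,1]$ be a non-increasing cut-off function, equal to $1$ on $[0,R/2]$ and to $0$ near $R$. Define $\theta\colon\hD\to\CPone$ by $\theta(y)=y/\chi(|y|)$. Let $\sE$ be the flat $G$-bundle on $\CPone\setminus\{c_1,\dots,c_a\}$ with monodromy $\mathbf u$, trivialised at $\infty$.

Since $n$ divides $d'$, there is a flat bundle $\sL$ on $\CP\setminus M$, with structure group $\langle\gamma\rangle\subset G$, whose monodromy around $M$ is $\gamma$. Trivialise it over the bidisc at the node. We define a flat bundle $\sE'$ on $\Delta\setminus V$ in three pieces:
\begin{itemize}
\item outside $\hD_0$ and the $\hD_k$, it is the restriction of $\psi^*\sL$;
\item it extends trivially over each $\hD_k$, which is possible because $\gamma^m=1$;
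\item over $\hD_0$ it is $\theta^*\sE$, glued by the chosen trivialisations.
\end{itemize}
The trivialisation of $\sL$ at the node also trivialises $\sE'$ along $\del\Delta$. For a suitable system of loops, the monodromy of $\sE'$ is $(\gamma^h\mathbf u\gamma^{-h},\gamma,\dots,\gamma)$ for some $h$.

Consider the map $\Delta\to\CPone$ which is a copy of $\theta$ on each of $j$ disjoint discs, and is $\infty$ elsewhere. The pull-back of $\sE$ has monodromy $(\mathbf u,\dots,\mathbf u)$. By Lemma~\ref{l:hurwitz}, precomposing with a diffeomorphism gives a map $P\colon\Delta\to\CPone$ such that $P\inv\{c_1,\dots,c_a\}=V$ and
\begin{equation}\label{e:iso}
P^*\sE\cong\sE',\quad\text{respecting the trivialisations along }\del\Delta.
\end{equation}
After an isotopy fixing $V$, we may assume that the zeros of $P$ are the $z_k$, and that $P$ is a local biholomorphism near $V$ and near the $z_k$. We may also assume that $P=\infty$ on each $\hD_k$ and on the annulus $R\le|x|\le3R$ at $x_\infty$. Extend $P$ by $\infty$ to a map $\Sigma\to\CPone$, of degree $j$.

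Write $P=p/q$, where $p,q$ are sections of $P^*\mathcal O(1)$. The bundle $N\otimes P^*\mathcal O(1)$ has degree $j+7$, so it has a smooth section $s$ with positive simple zeros exactly at the $x_k$. We choose $s$ so that, in local trivialisations,
\[
(p,q,s)=
\begin{cases}
(1,0,1)&\text{on the disc } |x|\le3R \text{ at } x_\infty,\\
(1,0,x)&\text{on each }\hD_k,\\
(P,1,1)&\text{near $V$ and near the $z_k$.}
\end{cases}
\]
For small $\delta>0$, let $\rho\colon\Delta\to[\delta,1]$ equal $1$ near $\del\Delta$ and $\delta$ outside the annulus $R\le|x|\le2R$, with $|d\rho|$ bounded independently of $\delta$. On $B$, define
\[
t(x,y)=\bigl[\,y\,p(x)\ :\ y\,q(x)+\rho(x)\chi(|y|)s(x)\,\bigr]\in\CPone.
\]
This map is undefined exactly at the points $(x_k,0)$ and $(z_k,-\delta)$. It equals $P(x)$ near $|y|=R$, and $\theta(y)$ near $\del\Delta\times\hD$.

We define $\sC$ as the union of three pieces: the part of $M$ outside $\psi(B)$, the branches of $M$ in the bidiscs $\hD_k\times\hD$, and the closures of the levels $t=c_i$. These levels have equations
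\begin{equation}\label{e:levels}
y\,(p-c_iq)=c_i\,\rho\,\chi(|y|)\,s,\qquad i=1,\dots,a.
\end{equation}
Near $|y|=R$ they are the fibres over $V$, and near $\del\Delta\times\hD$ they are the surfaces $y=c_i$. So they fit together with $M$, and with each other across the identified faces.

\subsection{The proof of Theorem~\ref{t:sharp}}
We first check that $\sC$ is symplectic. On the annulus at $x_\infty$, the levels are the graphs $y=c_i\rho(x)$, which are symplectic because the $c_i$ are small. Now take $\delta$ small. Away from that annulus and from $P\inv(c_i)$, the level~\eqref{e:levels} is a graph $C^1$-close to $Z$. Near a point of $P\inv(c_i)$, it is holomorphic for $|y|\le R/2$, and $C^1$-close to a holomorphic fibre for $|y|\ge R/2$. Thus it is symplectic everywhere.

Distinct levels meet only where $t$ is undefined. Near $(z_k,-\delta)$ they are the holomorphic curves $yP(x)=c_i(y+\delta)$, which form an ordinary $a$-fold point. Near $(x_k,0)$ they are the lines $y=c_i\delta x$. For small $\delta$, these meet the branches of $M$ only at the origin, in an ordinary $(a+m)$-fold point. So $\sC$ is a symplectic surface that is holomorphic near its singular points. It is therefore $J$-holomorphic for a compatible $J$, and it has the singularities listed in (i).

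Each level is homologous, relative to its boundary, to the zero section plus $j$ fibres. Hence $[\sC]=[M]+a[Z]$ and $d=d'+3a$, as required. Each level is connected and has $j$ necks, of which at most $a$ lie over $\hD_0$. Since $j>a$, every level is joined to $M$, so $\sC$ is irreducible.

Finally, we construct a flat $G$-bundle on $\CP\setminus\sC$. Outside $\psi(B)$ we use $\sL$. On $B$, outside the bidiscs $\hD_k\times\hD$, we use $t^*\sE$. There are three gluings to check.
\begin{itemize}
\item On the part of $\{|y|=R\}$ lying outside $\hD_0$ and the $\hD_k$, we have $t=P$. So~\eqref{e:iso} identifies $t^*\sE$ with $\sL$.
\item On each of the two identified faces, $t^*\sE$ is the pull-back of $\theta^*\sE$. On their common boundary torus, the two identifications with $\sL$ agree, because~\eqref{e:iso} respects the trivialisations.
\item The bundle is now defined on $\del(\hD_k\times\hD)\setminus\sC$. It extends over the inside, since the pair $(\hD_k\times\hD,\sC)$ is a cone on its boundary.
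\end{itemize}
The monodromy of this bundle is $\gamma$ around the strands of $M$, and it is $\mathbf u$ on a fibre over $\del\Delta$. So it is surjective, which proves (ii). \qed

\begin{proof}[Proof of Corollary~\ref{c:examples}]
(i) Write $Q=\prod_k\Phi_{n_k}$, and let $n$ be the least common multiple of the $n_k$. Put
\[
A=\bigoplus_k\Z[t]/(\Phi_{n_k}),\qquad G=A\rtimes\Z/n\Z.
\]
Since $Q(1)=1$, multiplication by $1-t$ is invertible on $A$. So all the elements $(v,1)$ are conjugate to $(0,1)$, finitely many of them generate $G$, and $[G,G]=A$.

Apply Theorem~\ref{t:sharp} with $m=0$ and $j$ large. For a generic line $L$, the commutator subgroup of $\pi_1(\CP\setminus(\sC\cup L))$ surjects onto $A$, compatibly with $t$. Hence $Q$ divides the Alexander polynomial.

The total Milnor number of $\sC$ is linear in $d$. Irreducible complex curves with the same data therefore exist, because they exist whenever the total Milnor number is at most $d^2/392$~\cite{GLS}. They satisfy~\eqref{e:nori}, also after adding a generic line, so their Alexander polynomial is $1$.

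(ii) Apply Theorem~\ref{t:sharp} to the dihedral group of order $2p$, for $p$ an odd prime, with $r=n=2$, $m=0$, and $j=3d/4-8$. The curve has $2j+7=3d/2-9$ quadruple points. Inequality~\eqref{e:nori} becomes $(d-12)^2>0$, which gives the assertion about complex curves.

It remains to see that the group of a given irreducible curve surjects onto only finitely many of these dihedral groups. Its integral Alexander module $A$ is finitely generated over $\Z[t,t\inv]$, and $1-t$ is invertible on it. So $A/(t+1)A$ is a finitely generated Abelian group on which $2$ is invertible, hence finite. A dihedral quotient of order $2p$ forces $p$ to divide its order. As $p$ varies, infinitely many isomorphism types of fundamental group must therefore occur.
\end{proof}

\end{document}
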